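\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbS}{\mathbb S}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cA}{\mathcal A}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The coarsening law in the three-dimensional $O(N)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
After a quench, a ferromagnet with continuous symmetry is predicted to be
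ordered at time $t$ over distances of order $t^{1/2}$, with an energy density
of order $1/t$. We prove this decay, up to logarithmic factors, for the
Langevin dynamics of the $O(N)$ model on $\Z^3$ with any fixed $N\ge14$, in the
regime of vanishing temperature. The bound holds in infinite volume and for
every translation invariant initial law. Its exponent is optimal when the
initial spins are independent and uniform. We also obtain a power law with a
smaller exponent in every dimension and for every $N\ge3$, which includes the
Heisenberg model.
\end{abstract}

\maketitle

\section{Introduction}

A ferromagnet that is suddenly cooled from a disordered state orders over a
length $L(t)$ which grows with time. For the $O(N)$ model with $N\ge3$ and a
dynamics without conservation law, the standard prediction is that
$L(t)\sim t^{1/2}$ and that the excess energy density is of order
$L(t)^{-2}\sim1/t$; see \cite{Bray,BR,NBM}. The prediction is least
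controversial for $N>d+1$, where the system has neither topological defects nor
textures. It rests on a scaling hypothesis, on simulations, and on the exact
solution at $N=\infty$.

The two halves of such a law are quite different. Kohn and Otto \cite{KO}
introduced a method for showing that coarsening is not too fast. To show that
it is not too slow, one has to deal with the many stationary configurations of
positive energy density, such as the spin waves
\begin{equation}\label{eq:wave}
S_x=(\cos\theta x_1,\sin\theta x_1,0,\dots,0),\qquad x\in\Z^d .
\end{equation}
No estimate valid for all solutions of the gradient flow can rule these out.
For $N=2$ and small $\theta$ they are linearly stable, and on a ring they are
metastable \cite{CS}. For $N\ge3$ they are unstable. However, in an infinite
system, instability alone says little about the time spent near stationary
configurations.

Rigorous work on related dynamics includes convergence to the harmonic map heat
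flow for smooth data \cite{GKMMN}, the limit $N\to\infty$ \cite{YZ}, and phase
ordering of the planar Ising model from strongly biased data \cite{GS}. We know
of no earlier proof that the $O(N)$ model in dimension $d\ge3$ coarsens at any
polynomial rate from disordered data. Here we prove a polynomial rate for all
$d\ge1$ and $N\ge3$, and the predicted rate for $d=3$ and $N\ge14$.

\subsection{Model and results}

A configuration is a map $S:\Z^d\to\bbS^{N-1}$, with formal Hamiltonian
$\sum_{\{x,y\}}(1-S_x\cdot S_y)$, where the sum is over nearest neighbor edges.
Let $\Delta Z_x=\sum_{y\sim x}(Z_y-Z_x)$, and let $P_v$ be the orthogonal
projection onto $v^\perp$. The local energy and the force at $x$ are
\[
V_x(S)=\sum_{y\sim x}(1-S_x\cdot S_y),\qquad
g_x(S)=P_{S_x}\Delta S_x=\Delta S_x+V_x(S)S_x .
\]
Given a continuous temperature $T(t)>0$, the Langevin dynamics is
\begin{equation}\label{eq:sde}
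dS_x=g_x(S)\,dt+\sqrt{2T(t)}\circ dW_x\,S_x,\qquad x\in\Z^d .
\end{equation}
The $W_x$ are antisymmetric $N\times N$ matrices whose entries above the
diagonal are independent standard Brownian motions, independent of $S(0)$. Thus
the noise acts on each spin as $T(t)$ times the Laplacian of the sphere. When
the law of $S(0)$ is translation invariant, the energy density is
\[
\cE(t)=\tfrac12\,\E\,V_0(S(t)).
\]
By the triangle inequality, $\E|S_x(t)-S_0(t)|^2\le2|x|_1^2\,\cE(t)$. So spins
are aligned over distances much smaller than $\cE(t)^{-1/2}$.

Our first two results apply to the dynamics at a constant inverse temperature
$\beta$, and more generally whenever
\begin{equation}\label{eq:T}
\beta^{-2}\le T(s)\le\beta^{-1}\qquad\text{for all }s\le t .
\end{equation}
The positive constants $\gamma,C,\beta_0$ below depend only on $d$ and $N$.

\begin{theorem}[$O(N)$ model in any dimension]\label{th:all}
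Let $d\ge1$ and $N\ge3$. If $\beta\ge\beta_0$ and \eqref{eq:T} holds, then for
every translation invariant initial law,
\[
\cE(t)\le(\log\beta)^C\,\big(t^{-1}+\beta^{-\gamma}\big)^{\alpha},
\]
where $\alpha=1/(d+4)$ if $N\ge4$ and $\alpha=1/(2d+9)$ if $N=3$.
\end{theorem}

The main result is that in three dimensions one can take $\alpha=1$.

\begin{theorem}[$O(N)$ model on $\Z^3$]\label{th:three}
Let $d=3$ and $N\ge14$. If $\beta\ge\beta_0$ and \eqref{eq:T} holds, then for
every translation invariant initial law,
\[
\cE(t)\le(\log\beta)^C\,\big(t^{-1}+\beta^{-\gamma}\big).
\]
\end{theorem}

Some dependence on the size of the noise is unavoidable, since a uniformly
rotated copy of \eqref{eq:wave} is translation invariant and does not move at
$T=0$. The theorems say that this dependence is only logarithmic. One can
therefore let the temperature vanish as a large power of time, and obtain a
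statement about $t\to\infty$.

\begin{theorem}[The coarsening exponent]\label{th:cool}
Let $d=3$, $N\ge14$ and $T(t)=(1+t)^{-p}$ with $p\ge1/\gamma$. For every
translation invariant initial law and all large $t$,
\begin{equation}\label{eq:upper}
\cE(t)\le\frac{(p\log t)^C}{t}.
\end{equation}
If the initial spins are independent and uniform, then
$\int_0^\infty\cE(t)\,dt=\infty$. In that case
\[
\limsup_{t\to\infty}\frac{\log\cE(t)}{\log t}=-1 .
\]
\end{theorem}

\subsection{Discussion and open problems}

The heuristic behind the growth law is the balance $-\cE'\approx\cE^2$ between
dissipation and energy \cite{BR}. We prove a time-averaged form of the
inequality $-\cE'\gtrsim\cE^2$, up to logarithms. There are four ingredients.

The first is the instability of sphere-valued maps along the fields
$P_{S_x}v$, $v\in\R^N$, which pull all spins towards a pole. Averaging the
second variation over these fields goes back to Leung \cite{Leung} for harmonic
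maps, and to Markdahl, Thunberg and Gon\c calves \cite{MTG} on graphs. Caputo,
Ott and Shapira \cite{COS} use the same deformation to lower the energy of the
$O(N)$ model on a cycle.

The second is that a very weak noise suffices to leave an unstable region. We
compare two nearby trajectories, as Jin et al.\ \cite{Jin} do for saddle points
in finite dimension. To localize the comparison in an infinite system without a
spectral gap, we follow a Rayleigh quotient in the manner of Agmon and
Nirenberg \cite{AN}. These two ingredients give Theorem~\ref{th:all}.

For Theorem~\ref{th:three} we need to know that a nearly stationary structure
of size $r$ is unstable at a rate of about $r^{-2}$, for all $r$ down to the
lattice spacing. In the continuum, Schoen and Uhlenbeck \cite{SU} exclude
stable structures by combining the second variation with Bochner's formula. The
third ingredient is a lattice inequality of this type which requires no
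smoothness, Lemma~\ref{lem:bochner}. A regularity theory for energy minimizing
lattice maps was recently developed by Garban and de Montgolfier \cite{GM}, but
the configurations met by the dynamics need not be minimizers.

Finally, small defects might enter a smooth region while we wait for it to
move. In the continuum this is controlled by Struwe's monotonicity formula
\cite{Struwe}, for which we have no lattice analogue. The fourth ingredient,
Lemma~\ref{lem:smooth}, replaces it. It combines smoothing for data of small
oscillation, as in \cite{KL}, with a relative energy estimate of the kind used
for weak--strong uniqueness, see e.g.\ \cite{LMR}.

Our results do not cover the whole prediction. The restriction $N\ge14$ is used
only in Lemma~\ref{lem:unstable}, and we do not believe that it is needed.

\begin{conjecture}
Theorem~\ref{th:three} holds for every $N\ge4$.
\end{conjecture}

We also leave open the limit $t\to\infty$ at a fixed positive temperature, the
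noiseless flow from random data, and a lower bound on $\cE(t)$ of order $1/t$
at every time.

\section{Unstable configurations}

In this section $d\ge1$ and $N\ge3$ are arbitrary.

\subsection{Notation and preliminaries}

On $\Z^d$ we write $|x|$ for the sup norm, $B_R(z)=\{x:|x-z|\le R\}$ and
$B_R=B_R(0)$. For a field $Z$, let $\|Z\|$ be its $\ell^2$ norm, and set
\[
|\nabla Z|_x^2=\sum_{y\sim x}|Z_y-Z_x|^2,\qquad
\|\nabla Z\|^2=\sum_{\{x,y\}}|Z_y-Z_x|^2 .
\]
In particular $V_x(S)=\frac12|\nabla S|_x^2\le4d$. Let $|\nabla^2Z|_x$ be the
maximum of $|Z_{x+\xi+\xi'}-Z_{x+\xi}-Z_{x+\xi'}+Z_x|$ over unit lattice
vectors $\xi,\xi'$.

Until Section~\ref{sec:cool} we assume that $\beta$ is large. After changing
$T$ beyond time $t$, we may assume that \eqref{eq:T} holds at all times. Put
\[
\ell=\log\beta,\qquad\sigma=\beta^{-1/4},\qquad k=N-1 .
\]
Constants $c,C$ depend only on $d,N$. A number is \emph{moderate} if it lies in
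$[\beta^{-\kappa},\beta^\kappa]$. We take $\kappa=\kappa(d,N)\in(0,1/10)$ so
small that each of the finitely many monomials in $\ell$ and in moderate
numbers that occur below is at most $\beta^{1/8}$. We set $\gamma=\kappa/10$.

Let $D(t)=\E|g_0(S(t))|^2$. The It\^o correction in \eqref{eq:sde} is
$-kTS_x\,dt$, so It\^o's formula and translation invariance give
\begin{equation}\label{eq:diss}
\cE'(t)\le-D(t)+C/\beta .
\end{equation}

It is convenient to turn \eqref{eq:sde} into an ordinary differential equation.
Let $O_x(s)\in SO(N)$ solve $dO_x=\sqrt{2T}\circ dW_x\,O_x$ with $O_x(0)=I$.
Then $U_x=O_x^{-1}S_x$ satisfies
\begin{equation}\label{eq:ode}
\dot U_x=O_x^{-1}g_x(S)=g_x(U)+\zeta_x(U),\qquad
\zeta_x(U)=P_{U_x}\sum_{y\sim x}(O_x^{-1}O_y-I)U_y .
\end{equation}
The right side is a uniformly bounded and uniformly Lipschitz function of the
spins at $x$ and its neighbors. This also shows that \eqref{eq:sde} has a
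unique strong solution. Define the event
\[
\cG=\big\{|O_x(s)-I|\le\sigma\text{ for all }x\in B_\beta,\
s\le\beta^{1/4}\big\}.
\]
By the Burkholder--Davis--Gundy inequality,
$\E\sup_{s\le\beta^{1/4}}|O_x(s)-I|^n\le C_n\beta^{-3n/8}$ for every $n$. A
union bound gives $\P(\cG^c)\le1/\beta$. On $\cG$, in all the space-time
regions used below, $|U_x-S_x|\le\sigma$, and both $|\zeta_x|$ and the Lipschitz
constant of $\zeta_x$ are at most $C\sigma$. This construction can be restarted
at any deterministic time.

\subsection{The second variation}

A field $Z$ is \emph{tangent} to $S$ if $Z_x\cdot S_x=0$ for all $x$. The
Hessian of the Hamiltonian on finitely supported tangent fields is
\[
Q_S(Z)=\|\nabla Z\|^2-\sum_xV_x(S)|Z_x|^2 .
\]

\begin{definition}
A configuration $S$ is \emph{$\lambda$-unstable in} a box $B$ if there is a
tangent field $Z\ne0$ supported in $B$ with $Q_S(Z)\le-\lambda\|Z\|^2$.
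\end{definition}

\begin{lemma}\label{lem:average}
Let $u_{xy}=1-S_x\cdot S_y$ and
$\Gamma_x=(N-3)V_x+\sum_{y\sim x}u_{xy}^2$. If a real function $\phi\ne0$
supported in $B$ satisfies
\[
k\|\nabla\phi\|^2+k\lambda\|\phi\|^2\le\sum_x\Gamma_x\phi_x^2 ,
\]
then $S$ is $\lambda$-unstable in $B$.
\end{lemma}

\begin{proof}
Let $Z^a_x=\phi_xP_{S_x}\mathrm e_a$, where $\mathrm e_1,\dots,\mathrm e_N$ is
an orthonormal basis. Then $\sum_a|Z^a_x|^2=k\phi_x^2$. On an edge with
$u=u_{xy}\in[0,2]$ we have
$\operatorname{tr}(P_{S_x}P_{S_y})=k-2u+u^2$. The contribution of this edge to
$\sum_aQ_S(Z^a)$ is therefore
\begin{multline*}
k(\phi_x-\phi_y)^2+2\phi_x\phi_y(2u-u^2)-ku(\phi_x^2+\phi_y^2)\\
\le k(\phi_x-\phi_y)^2-(\phi_x^2+\phi_y^2)\big((k-2)u+u^2\big).
\end{multline*}
Summing over edges gives $\sum_a\big(Q_S(Z^a)+\lambda\|Z^a\|^2\big)\le0$. One of
the nonzero $Z^a$ is the required field.
\end{proof}

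\subsection{Leaving an unstable configuration}

The next statement makes no assumption on the configuration outside a finite
box.

\begin{proposition}\label{prop:escape}
Let $r\ge1$, $\lambda\le r^{-2}$ and $\delta=\lambda r^2/\ell$ be moderate, and
set
\[
R=\ell^2r/\delta,\qquad\tau=20\ell/\lambda .
\]
Let $\bar S$ be $\lambda$-unstable in $B_{r/\delta}$, and assume that
$|\nabla\bar S|\le4d/r$ and $|\Delta\bar S|\le4d/r^2$ on $B_{2R}$. For the
dynamics started from $\bar S$, the event
\[
\cF=\big\{|S(s)-\bar S|+r|\nabla(S(s)-\bar S)|\le\delta
\text{ on }B_{2R}\text{ for all }s\le\tau\big\}
\]
has probability at most $2/3$.
\end{proposition}

\begin{proof}
We construct a second trajectory with almost the same law, and show that on
$\cG$ the two cannot both stay near $\bar S$.

\smallskip\noindent\emph{Step 1: The second trajectory.}
Choose a tangent field $\psi$ supported in $B_{r/\delta}$ with $\|\psi\|=1$ and
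$Q_{\bar S}(\psi)\le-\lambda$. Let
\[
w_x=\exp\big(-(1+\delta^2|x|_2^2/r^2)^{1/2}\big).
\]
Then $|\nabla w|\le C(\delta/r)w$ and $|\Delta w|\le C(\delta/r)^2w$. Moreover
$w\ge c$ on the support of $\psi$, and $w\le e^{-\ell^2}$ outside $B_R$.

Let $\tilde S$ solve \eqref{eq:sde} with the same initial condition and noise,
and with the additional drift
$b_x=\beta^{-2}P_{\tilde S_x}\psi_x/w_x$ during the time interval
$[0,1/\beta]$. Adding this drift amounts to shifting $W_x$ by
$\int(2T)^{-1/2}(b_x\tilde S_x^{\mathsf T}-\tilde S_xb_x^{\mathsf T})\,ds$. By
Girsanov's theorem and $T\ge\beta^{-2}$, the relative entropy of the law of
$\tilde S$ with respect to that of $S$ is at most $C\beta^{-3}$. Let
$\tilde\cF$ be the event $\cF$ for $\tilde S$. Pinsker's inequality gives
$\P(\tilde\cF)\ge\P(\cF)-1/\beta$.

It suffices to prove that $\cF\cap\tilde\cF\cap\cG$ is empty, since then
$2\P(\cF)\le1+2/\beta$. Assume that this event occurs. Put
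$\tilde U=O^{-1}\tilde S$ and
\[
X=\tilde U-U,\qquad Z_x=\bar P_xX_x,\qquad Y=\mathbf 1_{B_R}\,wZ,
\qquad\text{where }\bar P_x=P_{\bar S_x}.
\]
By \eqref{eq:ode} and Gronwall's lemma, $\|X(s)\|\le C\beta^{-3}$ for
$s\le1/\beta$. During this time $O_x=I+O(\sigma)$ and
$\tilde S_x=\bar S_x+O(\sigma)$ on the support of $\psi$. Integrating the
equation for $X$, we get
\begin{equation}\label{eq:start}
\|\beta^3Y(1/\beta)-\psi\|\le C\sigma .
\end{equation}

\smallskip\noindent\emph{Step 2: The equation for $Y$.}
Let $1/\beta\le s\le\tau$ and $x\in B_R$. For any field $F$ write
$[F]_x=r^{-1}|\nabla F|_x+r^{-2}|F_x|$. On $B_{R+1}$, both $U$ and $\tilde U$
satisfy the bound in the definition of $\cF$ with $2\delta$ in place of
$\delta$. With $\hat U=(U+\tilde U)/2$ and $\hat V=(V(U)+V(\tilde U))/2$,
\[
\dot X=\Delta X+\hat VX+\big(V(\tilde U)-V(U)\big)\hat U
+\zeta(\tilde U)-\zeta(U).
\]
Here
\[
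|\hat V-V(\bar S)|\le C\delta r^{-2},\qquad
|V(\tilde U)-V(U)|\le Cr^{-1}|\nabla X|,\qquad|\bar P\hat U|\le2\delta ,
\]
and $|\zeta(\tilde U)-\zeta(U)|\le C\sigma r^2[X]\le\delta[X]$.

Write $X=Z+n\bar S$. Since $X\cdot\hat U=0$, we have
$n=X\cdot(\bar S-\hat U)$. Hence $[n]+[n\bar S]\le C\delta[X]$, and so
$[X]\le2[Z]$ because $\delta\le1/\ell$. Also
\[
\bar P_x\Delta(n\bar S)_x
=\sum_{y\sim x}(n_y-n_x)\bar P_x(\bar S_y-\bar S_x)
+n_x\bar P_x\Delta\bar S_x=O([n]_x).
\]
Projecting the equation for $X$ therefore gives
\[
\dot Z=\bar P\Delta Z+V(\bar S)Z+O(\delta[Z])\qquad\text{on }B_R .
\]
The bounds on $w$ imply $|\Delta(wZ)-w\Delta Z|\le C\delta w[Z]$ and
$w[Z]\le C[wZ]$. Truncating $wZ$ to $B_R$ only creates errors
$O(e^{-\ell^2})$ at the boundary sites. Thus
\begin{equation}\label{eq:Y}
\dot Y=\cA Y+\eta,\qquad
\|\eta\|\le C\delta\big(r^{-1}\|\nabla Y\|+r^{-2}\|Y\|\big)+\beta^{-10},
\end{equation}
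where $\cA Y=\mathbf 1_{B_R}(\bar P\Delta Y+V(\bar S)Y)$. The operator $\cA$ is
symmetric on tangent fields supported in $B_R$, and
$\langle Y,\cA Y\rangle=-Q_{\bar S}(Y)$.

\smallskip\noindent\emph{Step 3: Exponential growth.}
Let $q=\langle Y,\cA Y\rangle/\|Y\|^2$. By \eqref{eq:start}, at time $1/\beta$
we have $q\ge3\lambda/4$ and $\|Y\|\ge\beta^{-3}/2$. As long as $q\ge\lambda/2$
and $\|Y\|\ge\beta^{-4}$, we have
\[
\|\nabla Y\|^2\le\sum_xV_x(\bar S)|Y_x|^2\le Cr^{-2}\|Y\|^2 ,
\]
so that $\|\eta\|\le C\lambda\ell^{-1}\|Y\|$ by \eqref{eq:Y}. It follows that
\[
\dot q=\frac{2\|(\cA-q)Y\|^2+2\langle(\cA-q)Y,\eta\rangle}{\|Y\|^2}
\ge-\frac{\|\eta\|^2}{2\|Y\|^2}\ge-\frac{C\lambda^2}{\ell^2},
\]
and that $\frac d{ds}\log\|Y\|\ge q-C\lambda/\ell\ge\lambda/4$. The total loss
of $q$ before time $\tau$ is at most $C\lambda/\ell$. Hence both conditions
persist up to time $\tau$, and $\|Y(\tau)\|\ge c\beta^{-3}e^{5\ell}=c\beta^2$.
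This contradicts $\|Y\|\le2|B_R|^{1/2}\le\beta$.
\end{proof}

\section{$O(N)$ model in any dimension}

Theorem~\ref{th:all} follows from Proposition~\ref{prop:escape} with $r=1$, for
which the derivative bounds on $\bar S$ always hold.

\begin{proof}[Proof of Theorem~\ref{th:all}]
Let $m=1$ if $N\ge4$ and $m=2$ if $N=3$, so that $\Gamma_x\ge cV_x^m$. Suppose
that $\cE(s)\ge a\ge\beta^{-\gamma}$. Let $\lambda=c_1a^m$ with a small constant
$c_1$, and let $\phi_x=(1-\sqrt\lambda\,|x|)_+$. Then
$\|\nabla\phi\|^2\le C\lambda\|\phi\|^2$.

At time $s$, the random variable $\sum_x\Gamma_x\phi_x^2/\|\phi\|^2$ is bounded
by $C$ and has mean at least $ca^m$. It therefore exceeds $ca^m/2$ with
probability at least $c'a^m$. If $c_1$ is small enough, Lemma~\ref{lem:average}
shows that $S(s)$ is $\lambda$-unstable in $B_{1/\sqrt\lambda}$ with probability
at least $\lambda$.

Apply Proposition~\ref{prop:escape} at time $s$, with $\delta=\lambda/\ell$,
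$R=\ell^3/\lambda$ and $\tau=20\ell/\lambda$. With probability at least
$\lambda/3-1/\beta$, the event $\cG$ occurs and some spin in $B_{2R+1}$ moves by
at least $c\delta$ before time $s+\tau$. Since $|\dot U_x|=|g_x(S)|$, this spin
satisfies $\int_s^{s+\tau}|g_x|^2\ge c\delta^2/\tau$. Taking expectations,
\[
\int_s^{s+\tau}D(u)\,du\ge\frac{c\lambda\delta^2}{\tau R^d}
\ge\ell^{-C}\lambda^{d+4}.
\]
By \eqref{eq:diss}, after increasing $C$, we get
$\cE(s+\tau)\le\cE(s)-\ell^{-C}\lambda^{d+4}$.

Consequently an energy of at most $2a$ falls below $a$ within time
$\ell^Ca^{1-m(d+5)}=\ell^Ca^{-1/\alpha}$. Summing over dyadic levels, $\cE$
falls below any $a\in[\beta^{-\gamma},1]$ before time $\ell^Ca^{-1/\alpha}$.
Afterwards it increases at rate at most $C/\beta$. This proves the theorem for
$t\le\beta^\gamma$. For larger $t$, start the argument at time
$t-\beta^\gamma$.
\end{proof}

\section{$O(N)$ model on $\Z^3$}

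We now prove Theorem~\ref{th:three}. Throughout this section $d=3$ and
$N\ge14$.

\subsection{General strategy}

We ignore logarithms in this paragraph. Consider a box of side $r$ on which the
configuration oscillates, and near which it does not oscillate at any smaller
scale. If the box dissipates little energy, then it stays smooth and nearly at
rest, by Lemma~\ref{lem:smooth}, and it is $r^{-2}$-unstable, by
Lemma~\ref{lem:unstable}. Proposition~\ref{prop:escape} forbids this with
probability at least $1/3$. So the box dissipates on average an energy $r$ in a
time $r^2$, that is, $r^{-4}$ per site and unit time. This leads to the tail
bound $\P(V_0>r^{-2})\lesssim r^4D$ on time average, and then to
$\cE\lesssim r^{-2}+r^2D$.

\subsection{A discrete Bochner inequality}

Fix a configuration $S$ and $\rho\ge1$, and put
\[
f_x=|\nabla S|_x=\sqrt{2V_x},\qquad\chi_x=e^{-|x|/\rho},\qquad
A=\sum_x\chi_x^2V_x^2 .
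\]

\begin{lemma}\label{lem:bochner}
For every configuration $S$,
\[
\|\nabla(\chi f)\|^2\le2\sum_x\chi_x^2|\Delta S_x|^2-\frac{e^{-1/\rho}}3\,A
+C\sum_x\chi_x^2\Big(\frac{|\Delta S_x|f_x}\rho+\frac{f_x^2}{\rho^2}\Big).
\]
\end{lemma}

\begin{proof}
Let $F_x\in\R^{6N}$ have components $F_x^\xi=S_{x+\xi}-S_x$, indexed by the six
unit lattice vectors $\xi$. Then $|F_x|=f_x$, and
\begin{equation}\label{eq:kato}
\|\nabla(\chi f)\|^2=\|\nabla(\chi F)\|^2-\sum_{\{x,y\}}\chi_x\chi_yG_{xy},
\qquad G_{xy}=2(f_xf_y-F_x\cdot F_y)\ge0 .
\end{equation}
Summation by parts gives
\[
\|\nabla(\chi F)\|^2=-\sum_x\chi_x^2F_x\cdot\Delta F_x
+\sum_{\{x,y\}}(\chi_x-\chi_y)^2F_x\cdot F_y .
\]
The last sum is at most $C\rho^{-2}\sum\chi^2f^2$. Since
$\Delta F_x^\xi=\Delta S_{x+\xi}-\Delta S_x$, the first term equals
\[
\sum_x\Delta S_x\cdot\sum_{y\sim x}(\chi_x^2+\chi_y^2)(S_y-S_x)
\le2\sum_x\chi_x^2|\Delta S_x|^2+\frac C\rho\sum_x\chi_x^2|\Delta S_x|f_x .
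\]

It remains to bound $G_{xy}$ from below, and here we use the curvature of the
sphere. Let $y=x+\xi$, and let
\[
a_-=|S_x-S_{x-\xi}|^2,\qquad a=|S_y-S_x|^2,\qquad a_+=|S_{y+\xi}-S_y|^2 .
\]
Suppose that $a>0$, so that $f_x,f_y>0$. Then $G_{xy}=f_xf_y|v|^2$ with
$v=F_x/f_x-F_y/f_y$. As the spins are unit vectors,
\[
v^\xi\cdot S_y=\frac a{2f_x}+\frac{a_+}{2f_y},\qquad
-v^{-\xi}\cdot S_x=\frac{a_-}{2f_x}+\frac a{2f_y}.
\]
Keeping only these two components of $v$, we find
\[
G_{xy}\ge\frac14\Big(a^2\Big(\frac{f_y}{f_x}+\frac{f_x}{f_y}\Big)
+2aa_++2aa_-\Big)
\ge\frac a4\big((a+a_-)+(a+a_+)\big).
\]
The final bound also holds if $a=0$. For each coordinate axis $i$, let $b_x^i$
be the sum of the two squared increments of $S$ at $x$ along that axis. Then
$b_x^1+b_x^2+b_x^3=2V_x$. Since
$\chi_x\chi_y\ge e^{-1/\rho}\max(\chi_x^2,\chi_y^2)$, we obtain
\[
\sum_{\{x,y\}}\chi_x\chi_yG_{xy}
\ge\frac{e^{-1/\rho}}4\sum_x\chi_x^2\sum_{i=1}^3(b_x^i)^2
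\ge\frac{e^{-1/\rho}}3\,A .
\]
Inserting this in \eqref{eq:kato} completes the proof.
\end{proof}

\begin{lemma}\label{lem:unstable}
Let $\rho\ge\ell$ be moderate. If $A\ge\sqrt\ell/\rho$ and
$\sum_x\chi_x^2|g_x|^2\le A/\ell$, then $S$ is $\rho^{-2}$-unstable in
$B_{\ell^2\rho}$.
\end{lemma}

\begin{proof}
Below, $o(1)$ refers to $\beta\to\infty$. From $|\Delta S_x|^2=V_x^2+|g_x|^2$ we
get $\sum\chi^2|\Delta S|^2=(1+o(1))A$. Since $\sum\chi^2\le C\rho^3$, the
Cauchy--Schwarz inequality gives
\[
\rho^{-2}\sum_x\chi_x^2f_x^2\le C(A/\rho)^{1/2}=o(1)A .
\]
Thus Lemma~\ref{lem:bochner} yields $\|\nabla(\chi f)\|^2\le(5/3+o(1))A$.

Let $\phi=\chi f\,\mathbf 1_{B_{\ell^2\rho}}$. The truncation changes each of
the sums involved by at most $1/\beta=o(1)A$. Hence
\[
k\|\nabla\phi\|^2+k\rho^{-2}\|\phi\|^2\le\Big(\frac{5k}3+o(1)\Big)A,\qquad
\sum_x\Gamma_x\phi_x^2\ge\big(2(k-2)-o(1)\big)A .
\]
Finally $5k/3<2(k-2)$ exactly when $k>12$, that is, when $N\ge14$. So
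Lemma~\ref{lem:average} applies.
\end{proof}

\subsection{Local smoothing}

We say that a configuration $U$ is \emph{$(\epsilon,r)$-flat} on a box if
\[
|U_x-U_y|\le\epsilon\,(1+|x-y|/r)\qquad\text{for all $x,y$ in the box.}
\]

\begin{lemma}\label{lem:smooth}
Let $r\ge1$ and $\epsilon\le\ell^{-2}$ be moderate. Let $U(s)$ be a path of
configurations with $\dot U=g(U)+\zeta$, where $|\zeta|\le C$ everywhere and
$|\zeta|\le C\sigma$ on $B_{\ell^2r}(z)$. If $U(0)$ is $(\epsilon,r)$-flat on
$B_{\ell^2r}(z)$, then for $r^2/2\le s\le r^2$,
\[
|U_z(s)-U_z(0)|+r|\nabla U(s)|_z+r^2|\nabla^2U(s)|_z\le C\epsilon .
\]
\end{lemma}

\begin{proof}
We may take $z=0$. Let $\pi$ be the coordinatewise projection of $\Z^3$ onto
$B_{\ell^2r}$. Then $\Sigma(0)=U(0)\circ\pi$ is $(\epsilon,r)$-flat on all of
$\Z^3$. Let $\Sigma$ solve $\dot\Sigma=g(\Sigma)$. We first prove the bounds for
$\Sigma$, and then compare $U$ with $\Sigma$. Throughout, $s\le r^2$ and
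$\mu=\mu(s)=1/(1+s)$, so that $r^{-2}\le2\mu$.

The kernel $p_s$ of $e^{s\Delta}$ satisfies the standard estimates
\[
\sum_y|\nabla^jp_s|_y\,(1+\mu^{1/2}|y|)\le C\mu^{j/2},\qquad j=0,1,2 .
\]
Together with flatness, they give $|e^{s\Delta}\Sigma(0)-\Sigma(0)|\le
C_1\epsilon$ and $|\nabla^je^{s\Delta}\Sigma(0)|\le C_1\epsilon\mu^{j/2}$ for
$j=1,2$. As long as $\sup_x|\nabla\Sigma|_x\le2C_1\epsilon\mu^{1/2}$, the
nonlinear term $V(\Sigma)\Sigma$ is at most $C\epsilon^2\mu$. Its contribution
to $\nabla^j\Sigma(s)$ in Duhamel's formula is then at most
\[
C\epsilon^2\int_0^s\frac{du}{(1+s-u)^{j/2}(1+u)}\le C\epsilon^2\ell\,\mu^{j/2},
\qquad j=0,1,2 .
\]
Since $\epsilon\ell\le1/\ell$, a continuity argument shows that, everywhere and
for all $s\le r^2$,
\begin{equation}\label{eq:Sigma}
|\Sigma(s)-\Sigma(0)|\le C\epsilon,\qquad
|\nabla^j\Sigma(s)|\le C\epsilon\mu^{j/2}\quad(j=1,2).
\end{equation}
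In particular $V(\Sigma)\le\mu$ and $|\dot\Sigma|\le|\Delta\Sigma|\le\mu$.

Now let $X=U-\Sigma$. Then $\dot X=\Delta X+\Xi+\zeta$ with
$\Xi=V(U)U-V(\Sigma)\Sigma$. We have no useful bound on $V(U)$. However, the
relations $U\cdot\dot U=\Sigma\cdot\dot\Sigma=0$ give the identity
\[
\Xi\cdot\dot X=\big(V(\Sigma)-V(U)\big)X\cdot\dot\Sigma+V(\Sigma)\,X\cdot\dot X .
\]
Using $|X|\le2$ and
$|V(U)-V(\Sigma)|\le|\nabla\Sigma||\nabla X|+\frac12|\nabla X|^2$, we deduce
\begin{equation}\label{eq:Xi}
\Xi\cdot\dot X\le\tfrac14|\dot X|^2+C\mu\big(|\nabla X|^2+\mu|X|^2\big).
\end{equation}
Let $w_x=e^{-|x|/r}$ and
$\Phi=\sum_xw_x\big(\frac14|\nabla X|_x^2+\mu|X_x|^2\big)$. Summing by parts and
using $\dot\mu\le0$,
\[
\dot\Phi\le\sum_xw_x\Big(-\dot X_x\cdot\Delta X_x
+\frac Cr|\dot X_x||\nabla X|_x+2\mu|X_x||\dot X_x|\Big).
\]
Substitute $-\dot X\cdot\Delta X=-|\dot X|^2+\Xi\cdot\dot X+\zeta\cdot\dot X$,
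apply \eqref{eq:Xi}, and absorb the terms linear in $\dot X$ into
$-|\dot X|^2$. This gives
\[
\dot\Phi\le C\mu\Phi+C\sum_xw_x|\zeta_x|^2\le C\mu\Phi+Cr^3\sigma^2 .
\]
Since $X(0)$ vanishes on $B_{\ell^2r}$, we have $\Phi(0)\le\sigma^2$. Since
$\int_0^{r^2}\mu=\log(1+r^2)$, Gronwall's lemma yields $\Phi\le Cr^C\sigma^2$.
Hence $|X|\le Cr^C\sigma\le\epsilon/r^2$ on $B_2$, and the lemma follows from
\eqref{eq:Sigma}.
\end{proof}

We will combine this lemma with an elementary interpolation inequality.

\begin{lemma}\label{lem:interp}
Let $r\ge1$ be an integer and let $\theta$ be small. Suppose that
$|Z|+r|\nabla Z|+r^2|\nabla^2Z|\le C$ on $B_{2r}(x)$, and that
$\sum_{B_{2r}(x)}|Z|^2\le\theta r^3$. Then
$|Z_x|+r|\nabla Z|_x\le C'\theta^{1/10}$.
\end{lemma}

\begin{proof}
Let $a=\max_{B_r(x)}|Z|$. By the gradient bound, $|Z|\ge a/2$ on at least
$c(ar)^3$ sites of $B_{2r}(x)$. So $a^5\le C\theta$. If $\sqrt a\,r<1$, then
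$|\nabla Z|_x\le Ca\le C\sqrt a/r$. Otherwise, use
$|Z_{x+\xi}-Z_x|\le2a/n+Cn/r^2$, valid for $1\le n\le r$, with
$n=\lceil\sqrt a\,r\rceil$.
\end{proof}

\subsection{The cost of a rough box}

Let $M=\ell^{38}$. In what follows $r,r'\in\{1,2,4,\dots\}$.

\begin{definition}
For $z\in r\Z^3$, let $\omega(z,r)$ be the standard deviation of $S_x$ when $x$
is uniform in $B_{2r}(z)$. The pair $(z,r)$ is \emph{rough} if
$\omega(z,r)\ge\ell^{-4}$. It is \emph{minimal} if it is rough and there is no
rough pair $(z',r')$ with $r'<r$ and $|z'-z|\le2Mr$.
\end{definition}

\begin{lemma}\label{lem:flat}
Let $2\le r\le\beta^\gamma$. If there is no rough pair $(z',r')$ with $r'<r$ and
$|z'|\le2Mr$, then $S$ is $(C\ell^{-3},r)$-flat on $B_{Mr}$.
\end{lemma}

\begin{proof}
For $x\in B_{Mr}$ and $r'<r$, the box $B_{r'}(x)$ lies in some $B_{2r'}(z')$
with $(z',r')$ not rough. So the standard deviation of $S$ on $B_{r'}(x)$ is at
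most $C\ell^{-4}$. Comparing the averages of $S$ over these at most $\ell$
nested boxes, we see that $S_x$ is within $C\ell^{-3}$ of the average over
$B_{r/2}(x)$. If $|x-y|\le r/2$, the boxes $B_{r/2}(x)$ and $B_{r/2}(y)$ overlap
in a fixed fraction of their volume, so their averages differ by at most
$C\ell^{-4}$. Chaining such steps proves the claim.
\end{proof}

Let $\pi_r(s)$ be the probability that $(0,r)$ is minimal for $S(s)$.

\begin{proposition}\label{prop:cost}
For $r^2\le\beta^\gamma$ and $s\ge0$,
\[
\pi_r(s)\le\ell^C\Big(r^2\int_s^{s+\ell^{36}r^2}D(u)\,du+r^4D(s+r^2)\Big)
+\frac3\beta .
\]
\end{proposition}

\begin{proof}
We may take $s=0$. We will apply Proposition~\ref{prop:escape} at time $r^2$,
with $\bar S=S(r^2)$ and
\[
\rho=\ell^{17}r,\quad\lambda=\rho^{-2},\quad\delta=\ell^{-35},\quad
R=\ell^{37}r,\quad\tau=20\ell^{35}r^2 .
\]
Define
\[
\cD=\int_0^{r^2+\tau}\sum_{x\in B_{Mr}}|g_x(S(u))|^2\,du
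+r^2\sum_{x\in B_{Mr}}|g_x(\bar S)|^2 .
\]
In Steps 1 and 2 we assume that $(0,r)$ is minimal at time $0$, that $\cG$
occurs, and that $\cD\le\ell^{-400}r$. Since $|\dot U_x|=|g_x(S)|$, this implies
\begin{equation}\label{eq:L2}
\sum_{x\in B_{Mr}}|U_x(u)-U_x(r^2)|^2\le C\ell^{-365}r^3,
\qquad0\le u\le r^2+\tau .
\end{equation}

\smallskip\noindent\emph{Step 1: The box stays at rest.}
We claim that, for $r^2/2\le u\le r^2+\tau$, on $B_{3R}$,
\begin{equation}\label{eq:rest}
|U(u)-U(r^2)|+r|\nabla(U(u)-U(r^2))|\le\delta/2 .
\end{equation}
For $r=1$ this follows directly from \eqref{eq:L2}. For $r\ge2$ we prove by
induction on $j\ge1$ that \eqref{eq:rest} holds on
$\Lambda_j=B_{Mr-2j\ell^2r}$ for $jr^2/2\le u\le(j+1)r^2/2$, as long as
$u\le r^2+\tau$.

By Lemma~\ref{lem:flat}, $U(0)$ is $(C\ell^{-3},r)$-flat on $B_{Mr}$.
Lemma~\ref{lem:smooth} gives, on $B_{Mr-\ell^2r}$ and for $r^2/2\le u\le r^2$,
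\begin{equation}\label{eq:first}
|U(u)-U(0)|+r|\nabla U(u)|+r^2|\nabla^2U(u)|\le C\ell^{-3}.
\end{equation}
Then \eqref{eq:L2} and Lemma~\ref{lem:interp} bound the left side of
\eqref{eq:rest} on $\Lambda_1$ by $C\ell^{-36}\le\delta/2$. This is the case
$j=1$.

Let $j\ge2$. By \eqref{eq:first} and the induction hypothesis, $U((j-1)r^2/2)$
is within $C\ell^{-3}+\delta$ of $U(0)$ on $\Lambda_{j-1}$. It is therefore
$(\ell^{-2},r)$-flat there. Apply Lemma~\ref{lem:smooth} starting from that
time. It gives $r|\nabla U(u)|+r^2|\nabla^2U(u)|\le1$ on
$B_{Mr-(2j-1)\ell^2r}$ during the $j$-th time interval. Once more \eqref{eq:L2}
and Lemma~\ref{lem:interp} give \eqref{eq:rest} on $\Lambda_j$, with constants
that do not depend on $j$. There are at most $C\ell^{35}$ steps, so every
$\Lambda_j$ contains $B_{3R}$. The claim follows.

Since $|S-U|\le\sigma$, we conclude that the event $\cF$ occurs for the path
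$S(r^2+\cdot)$. The derivative bounds on $\bar S$ required in
Proposition~\ref{prop:escape} follow from \eqref{eq:first} if $r\ge2$, and are
automatic if $r=1$.

\smallskip\noindent\emph{Step 2: The box is unstable.}
By \eqref{eq:L2}, the standard deviation of $\bar S$ on $B_{2r}$ is still at
least $\ell^{-4}/2$. The Poincar\'e inequality on the box gives
$\sum_{B_{2r}}V_x(\bar S)\ge c\ell^{-8}r$. By the Cauchy--Schwarz inequality,
\[
A=\sum_x\chi_x^2V_x(\bar S)^2\ge c\ell^{-16}/r=c\ell/\rho .
\]
On the other hand $\sum_x\chi_x^2|g_x(\bar S)|^2\le\cD/r^2+1/\beta\le A/\ell$. By
Lemma~\ref{lem:unstable}, $\bar S$ is $\lambda$-unstable in
$B_{\ell^2\rho}\subset B_{r/\delta}$.

\smallskip\noindent\emph{Step 3: Conclusion.}
Consider the event that $(0,r)$ is minimal at time $0$, that $\bar S$ satisfies
the hypotheses of Proposition~\ref{prop:escape}, and that $\cF$ occurs. By that
proposition and the Markov property at time $r^2$, its probability is at most
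$\frac23\pi_r(0)$. Steps 1 and 2 therefore give
\[
\pi_r(0)\le\tfrac23\pi_r(0)+\P(\cD>\ell^{-400}r)+\P(\cG^c).
\]
Now use Markov's inequality and
$\E\cD=|B_{Mr}|\big(\int_0^{r^2+\tau}D+r^2D(r^2)\big)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:three}}

Fix a dyadic number $r_*\ge2$ and let $h=\ell^Kr_*^2$, where the constant
$K\ge37$ will be chosen below. Assume that $h\le\beta^\gamma$. Set
\[
I=[h/3,2h/3],\qquad J=\int_0^hD(u)\,du .
\]
The exponents $C$ in the next four displays do not depend on $K$.

Let $2\le r\le r_*$ and $s\in I$. Suppose that at time $s-r^2$ there is no rough
pair $(z',r')$ with $r'<r$ and $|z'|\le2Mr$. Then Lemmas~\ref{lem:flat}
and~\ref{lem:smooth} show that $V_0(S(s))\le r^{-2}$, on the event $\cG$ for the
noise restarted at time $s-r^2$.

If there is such a pair and it is not minimal, we can replace it by a rough pair
of smaller scale at distance at most $2Mr'$. After finitely many replacements we
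reach a minimal pair with $r'<r$ and $|z'|\le4Mr$. As $z'\in r'\Z^3$,
translation invariance gives
\[
\P\big(V_0(S(s))>r^{-2}\big)\le
C\sum_{r'<r}\Big(\frac{Mr}{r'}\Big)^3\pi_{r'}(s-r^2)+\frac1\beta .
\]
By Proposition~\ref{prop:cost} and Fubini's theorem,
\[
\int_I\pi_{r'}(s-r^2)\,ds\le\ell^C(r')^4J+3h/\beta .
\]
The dyadic sum $\sum_{r'<r}r^3r'$ is at most $r^4$. We arrive at the tail bound
\begin{equation}\label{eq:tail}
\int_I\P\big(V_0(S(s))>r^{-2}\big)\,ds\le\ell^Cr^4J+\beta^{-1/2}.
\end{equation}

Since $V_0\le12$, we have
$V_0\le r_*^{-2}+C\sum_{2\le r\le r_*}r^{-2}\mathbf 1\{V_0>r^{-2}\}$. Together
with \eqref{eq:tail}, this gives
\[
\frac1{|I|}\int_I\cE(s)\,ds\le r_*^{-2}+\ell^C\,\frac{r_*^2}h\,J+C\beta^{-1/2}.
\]
By \eqref{eq:diss}, the left side is at least $\cE(h)-Ch/\beta$, and
$J\le\cE(0)+Ch/\beta$. Choosing $K$ large enough, we obtain
\begin{equation}\label{eq:half}
\cE(h)\le\tfrac12\cE(0)+2r_*^{-2}.
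\end{equation}

This holds for every translation invariant initial law, so it can be iterated.
Let $n=\lceil\ell\rceil$, and let $r_*$ be the largest dyadic number for which
$nh\le\min(t,\beta^\gamma)$. If there is no such $r_*\ge2$, then $t\le\ell^C$ and
the theorem is trivial. Otherwise apply \eqref{eq:half} $n$ times, starting at
time $t-nh$. We get
\[
\cE(t)\le6\cdot2^{-n}+4r_*^{-2}\le\ell^C\big(t^{-1}+\beta^{-\gamma}\big),
\]
as required. \qed

\section{Vanishing temperature}\label{sec:cool}

It remains to prove Theorem~\ref{th:cool}. Its last assertion follows at once
from the other two.

\subsection{Upper bound}

Let $t$ be large and put $\beta=(t/2)^p$. Then $\beta^{-2}\le T(s)\le\beta^{-1}$
for $s\in[t/2,t]$, and $\beta^{-\gamma}\le2/t$. Apply Theorem~\ref{th:three} on
this time interval, with the law of $S(t/2)$ as the initial law. This proves
\eqref{eq:upper}.

\subsection{Lower bound}

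Let the initial spins be independent and uniform, and suppose that
$\int_0^\infty\cE<\infty$. For $s<t$, Duhamel's formula applied to
\eqref{eq:sde} reads
\[
S(t)=e^{(t-s)\Delta}S(s)+\int_s^te^{(t-u)\Delta}\big((V-kT)S\big)(u)\,du
+\int_s^t\sqrt{2T(u)}\,e^{(t-u)\Delta}\big(dW\,S\big)(u).
\]
At the origin, the last term is an It\^o integral with second moment at most
$2k\int_s^\infty T$. Since $|S_0(t)|=1$,
\[
1\le\E\big|(e^{(t-s)\Delta}S(s))_0\big|+\int_s^\infty(2\cE+kT)
+\Big(2k\int_s^\infty T\Big)^{1/2}.
\]
As $p>1$, we can fix $s$ so large that the last two terms add up to at most
$1/2$.

The field $S(s)$ has mean zero, by the symmetry $S\mapsto-S$. It is ergodic,
being a translation equivariant function of the i.i.d.\ family $(S_x(0),W_x)_x$.
By the spectral theorem for the translation group, $(e^{u\Delta}S(s))_0$
converges in $L^2$, as $u\to\infty$, to the projection of $S_0(s)$ onto the
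invariant random variables. This projection is zero. Letting $t\to\infty$ gives
$1\le1/2$, a contradiction. \qed

\end{document}
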